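# Unknotting number is not bounded by genus, and Stoimenow's conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive integer is the unknotting number, and the four-dimensional clasp number, of an alternating knot of Seifert genus one. We also disprove Stoimenow's conjecture that the unknotting number of a fibered positive knot equals its genus. The supremum of the ratio of the two invariants over such knots is exactly 2. Both results follow from an instanton bound on the normal Euler number of a projective plane in a definite four-manifold. The bound does not depend on the number of boundary components.

## 1. Introduction

We work in the smooth category. For a knot $K\subset S^3$, write $u$, $g$ and $g_4$ for the unknotting number, the Seifert genus and the slice genus. The clasp number $c_4(K)$ is the least number of double points of a generically immersed disc in $B^4$ bounded by $K$. Counting only positive double points defines $c_+(K)$. Thus $g_4\le c_4\le u$ and $c_+\le c_4$.

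### Earlier work

How much larger than the genus can $u$ and $c_4$ be?

Lower bounds for $u$ that come from the Seifert form never exceed $2g$ [FL]. Owens [Ow] showed that the genus one knot $9_{35}$ has $u=3$. Kronheimer and Mrowka asked whether $c_4-g_4$ can be arbitrarily large. Daemi–Scaduto [DS], Juhász–Zemke [JZ] and Feller–Park [FP] showed that it can, using connected sums and lower bounds that are at most $2g_4$. For example, for the $k$-fold sum of the genus one double twist knot $D_{m,n}$, Daemi and Scaduto prove
$$c_+(\#^kD_{m,n})\ \ge\ 2k\,\frac{(2m-1)(2n-1)}{4mn-1}.$$
To my knowledge, it has remained open whether $u$ is bounded on knots of genus one, and even whether the ratios $u/g$ and $c_4/g_4$ are bounded.

Positive knots satisfy $u\ge g_4=g$ [Ru2], and closures of positive braids satisfy $u=g$ [Ru1]. Stoimenow [Sto, Conjecture 4.1] conjectured that $u=g$ for all fibered positive knots. The equality is known to fail in the larger class of fibered strongly quasipositive knots [BT, Example 6.1].

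Kegel, Lewark, Manikandan, Misev, Mousseau and Silvero [KLM] proposed counterexamples to Stoimenow's conjecture. These are fibered positive knots $\mathcal K_n$ with $g(\mathcal K_n)=5n+2$ and $u(\mathcal K_n)\le 7n+2$. They conjectured that the upper bound is attained, and explained why the known lower bounds cannot show $u(\mathcal K_1)>g(\mathcal K_1)$.

### Results

For pretzel knots with positive odd parameters, we choose the chirality in which all crossings are positive.

**Theorem A.** *Let $h\ge1$, and let $p_1,\dots,p_{2h}$ be positive odd integers. For all sufficiently large odd $r$, the alternating pretzel knot $K=P(p_1,\dots,p_{2h},r)$ satisfies*
$$g(K)=g_4(K)=h,\qquad u(K)=c_4(K)=c_+(K)=\tfrac12(p_1+\dots+p_{2h}).$$

In particular, the genus one two-bridge knot $D_{m,n}=P(1,2m-1,2n-1)$ has $u=c_4=m$ for all large $n$. So no function of the Seifert genus bounds the unknotting number, or even the clasp number.

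**Theorem B.** *Stoimenow's conjecture is false. More precisely:*

1. *For odd $k\ge3$ and odd $M\ge1$ there are explicit fibered positive knots $F_{k,M}$ with*
$$g(F_{k,M})=\frac{(k+2)M-1}{2},\qquad \lim_{M\to\infty}\frac{u(F_{k,M})}{M}=\frac{2k+1}{2}.$$
2. *The supremum of $u/g$ over nontrivial fibered positive knots is $2$.*
3. *The knots of [KLM] satisfy $u(\mathcal K_n)=7n-o(n)$. All but finitely many of them are counterexamples.*
4. *We have $u(F_{3,M})>g(F_{3,M})$ for every odd $M>10^{18}$.*

*All four statements also hold with $c_4$ in place of $u$.*

Part 3 proves [KLM, Conjecture 5.4] asymptotically. We do not determine $u(\mathcal K_n)$ exactly, and we do not decide whether $\mathcal K_1$ is a counterexample. The constant in part 4 is very crude.

Both theorems come from general lower bounds for the *slicing degree* $\operatorname{sd}(K)$ of Nakamura and Qin [Na, Q]. This is the least $d$ such that $K$ bounds an embedded disc $D$ in some $B^4\,\#\,n\overline{\mathbb{CP}}{}^2$ with $[D]^2=-d$. Blowing up a positive double point lowers $[D]^2$ by $4$, and blowing up a negative one leaves it unchanged. We use the following standard facts (see [Q, §2]).

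- **(S1)** $\operatorname{sd}(K)\le 4c_+(K)\le 4c_4(K)\le 4u(K)$.
- **(S2)** $\operatorname{sd}(K\#K')\le \operatorname{sd}(K)+\operatorname{sd}(K')$.
- **(S3)** Suppose $K'$ is obtained from $K$ by changing a positive crossing to a negative one. Then there is a null-homologous annulus in $(S^3\times I)\,\#\,\overline{\mathbb{CP}}{}^2$ from $K$ (incoming) to $K'$ (outgoing). In particular $\operatorname{sd}(K')\le\operatorname{sd}(K)$.

In this paper a *tangle* is a pair of disjoint arcs in $D^2\times[0,1]$, both oriented from $\{x_1,x_2\}\times\{0\}$ to $\{x_1,x_2\}\times\{1\}$. The arcs may exchange $x_1$ and $x_2$. Tangles are multiplied by stacking. We write $\sigma$ for the single positive crossing and $\widehat T$ for the braid-like closure of $T$.

Let $w(T)$ be the sum of the signs of the crossings *between the two different strands* of $T$. It is additive under stacking. If $w(T)$ is odd, then $\widehat T$ is a knot. If it is even, then $\widehat T$ is a two-component link with linking number $w(T)/2$.

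**Theorem C.** *Let $T$ and $R$ be any tangles. As $M\to\infty$ through values for which $\widehat{T^MR}$ is a knot,*
$$\operatorname{sd}\big(\widehat{T^MR}\big)\ \ge\ 2w(T)M-o(M).$$

**Theorem D.** *Let $L$ be any oriented two-component link, with linking number $\ell$. Let $b$ be a band that joins its components compatibly with their orientations. Let $K_n$ be the knot obtained by attaching $b$ with $n$ additional full twists, in the sense that produces positive crossings. Then for all sufficiently large $n$,*
$$\operatorname{sd}(K_n)\ge4\ell,\qquad\text{and hence}\qquad u(K_n)\ge c_+(K_n)\ge\ell .$$

### The method

For an integer homology sphere $Y$, the Chern–Simons invariants $\operatorname{cs}(a)\in\mathbb R/\mathbb Z$ of flat $SU(2)$ connections form a finite set containing $0$. Let $\varepsilon(Y)\in(0,1]$ be the least positive real number that is congruent to some $\pm\operatorname{cs}(a)$ modulo $\mathbb Z$.

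**Theorem E.** *Let $W$ be a compact, oriented, simply connected, negative definite four-manifold whose boundary components $Y_1,\dots,Y_t$ are integer homology spheres. Let $P\subset\operatorname{int}W$ be an embedded $\mathbb{RP}^2$ with normal Euler number $e\ge3$. Then $t\ge1$, and for some $i$,*
$$e\le\frac1{4\varepsilon(Y_i)}.$$

Projective planes in closed definite manifolds were studied by Lawson [La] and by Levine–Ruberman–Strle [LRS, Theorem 10.1]. The proof of Theorem E follows the small-energy compactness method of Fintushel–Stern and Furuta [FS, Fu]; see also [HK].

The essential feature of Theorem E is that the bound does not grow with $t$. Given a product of tangles, we replace each factor by a power of $\sigma$. Each replacement costs $2$ in Euler number and creates one boundary component, which depends only on that factor. The resulting torus knot bounds a Möbius band, and this produces the projective plane. Theorem C follows. Theorem D is then proved by assembling many copies of $K_n$ into a single knot to which Theorem C applies.

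## 2. Proof of Theorem E

### 2.1. Standard gauge theory

Let $Z$ be a connected oriented Riemannian four-manifold with finitely many cylindrical ends, each modelled on a rational homology sphere. An *instanton* is an anti-self-dual $SU(2)$ connection of finite energy. We normalize energy so that the basic instanton on $S^4$ has energy $1$.

A flat connection $a$ on a three-manifold $Y$ is *nondegenerate* if $H^1(Y;\operatorname{ad}a)=0$. This holds for the trivial connection $\theta$ on a rational homology sphere. It holds for every flat connection if $\pi_1(Y)$ is finite.

An instanton with nondegenerate limits has a deformation complex with cohomology groups $H^0,H^1,H^2$. Here gauge transformations are allowed to converge to elements of the stabilizers of the limits. The *index* is $\dim H^1-\dim H^0-\dim H^2$, and the instanton is *regular* if $H^2=0$.

We use the following results. For (G1), (G3) and (G4) see [Do, Chapters 3–5] and [MMR]. For (G2) see [FU, Chapter 3] and [KM, §2].

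**(G1) Index.** The index depends only on the energy and the limits. The trivial connection has $\dim H^0=3$, $\dim H^1=3b_1(Z)$ and $\dim H^2=3b^+(Z)$. If two connections are glued along a common limit $a$, the resulting index is the sum of their indices and $\dim\operatorname{Stab}(a)$.

**(G2) Generic metrics.** Let $\operatorname{Pin}(2)$ be the normalizer of $U(1)$ in $SU(2)$. After a generic perturbation of the metric on a compact set, every non-flat instanton whose holonomy is not conjugate into $\operatorname{Pin}(2)$ is regular. Near such an instanton, the moduli space is a manifold whose dimension is the index.

**(G3) Compactness.** A sequence of instantons of energy at most $\kappa<1$ has a subsequence that converges on compact sets, modulo gauge. On an end where all flat connections are nondegenerate, a subsequence converges to a broken trajectory without loss of energy. Instantons on a half-cylinder whose slices stay in a sufficiently small neighbourhood of a nondegenerate flat connection converge to it exponentially, with uniform estimates.

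**(G4) Gluing.** Let $A$ be an instanton on $Z$ with $H^1=H^2=0$. Let $B$ be a regular irreducible instanton of index $1$ on the cylinder over one end, matching $A$ at a limit $a$. Then the instantons near the broken instanton $(A,B)$ form a copy of
$$(0,\infty)\times\big(\operatorname{Stab}(A)\backslash\operatorname{Stab}(a)/\operatorname{Stab}(B)\big).$$
They converge to $(A,B)$ exactly when the first coordinate tends to infinity.

### 2.2. The model near the projective plane

Let $\Gamma$ be the binary dihedral group of order $4e$, generated by the unit quaternions $\mu=\exp(\pi i/e)$ and $j$. It acts on $\mathbb H$ by left multiplication. Identify $\mathbb H$ with $\mathbb C^2$ using right multiplication by $i$, and give it the complex orientation. The action is then an irreducible representation $\rho:\Gamma\to SU(2)$. Since $e\ge3$,
$$\operatorname{tr}\rho(\mu)=2\cos(\pi/e)\ne0. \tag{1}$$

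Put $Q=\Gamma\backslash S^3$. The map $Q\to\operatorname{Pin}(2)\backslash S^3=\mathbb{RP}^2$ is a circle bundle, and its fibre represents $\mu$.

Left multiplication by $\lambda\in U(1)$ acts on $\mathbb C^2$ as $\operatorname{diag}(\lambda,\bar\lambda)$. Its orbits therefore form the mirror image of the Hopf fibration. They exhibit $S^3=\partial B^4$ as the oriented boundary of the disc bundle over $S^2$ with Euler number $+1$. Dividing by $\langle\mu\rangle$ multiplies the Euler number by $2e$. The remaining free involution, which covers the antipodal map, halves it.

Hence $Q$ is the oriented boundary of a tubular neighbourhood of $P$, and $\mu$ is a meridian of $P$. We may thus identify the end of $W\setminus P$ at $P$, preserving orientation, with the end at $0$ of
$$\mathcal C=\Gamma\backslash(\mathbb C^2\setminus\{0\}).$$
We give $\mathcal C$ its cylindrical metric, which is conformal to the flat one.

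**Lemma 2.1.** *Put $\kappa=1/(4e)$.*

1. *Every non-flat instanton on $\mathcal C$ has energy at least $\kappa$.*
2. *There is a regular instanton $B$ on $\mathcal C$ of energy $\kappa$ and index $1$, with limit $\rho$ at $0$ and trivial limit at $\infty$.*
3. *Every instanton on $\mathcal C$ of energy $\kappa$ is a translate of $B\otimes\chi$ for some character $\chi:\Gamma\to\{\pm1\}$. Its limits are $\rho\otimes\chi$ at $0$ and $\chi$ at $\infty$.*

*Proof.* Pull an instanton back to $\mathbb C^2\setminus\{0\}$. By conformal invariance and removal of singularities, it extends to an instanton on $S^4$. The charge of the extension is $4e$ times the original energy. This proves part 1.

An instanton of charge one on $S^4$ is determined by its centre in $\mathbb R^4$ and its scale [FU]. If its gauge class is $\Gamma$-invariant, the centre is $0$. After a dilation, it is then the Levi-Civita connection on the negative spinor bundle $S^-$ of the round sphere.

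The action of $SU(2)$ on $S^4$ lifts to the spinor bundles. At $0$ it is trivial on $S^+$ and standard on $S^-$. At $\infty$ these roles are exchanged, because inversion reverses orientation. The quotient by $\Gamma$ is therefore an instanton $B$ with the stated energy and limits.

The only automorphisms of the connection on $S^-$ are $\pm1$. So any other lift of the $\Gamma$-action that preserves the connection differs from this one by a character $\chi$. This proves part 3.

Finally, the deformation cohomology of $B$ is the $\Gamma$-invariant part of that on $S^4$. On $S^4$ we have $H^0=H^2=0$ and $H^1=\mathbb R\oplus\mathbb R^4$, corresponding to scale and centre. The invariant part of $H^1$ is $\mathbb R$. This completes part 2. ∎

### 2.3. A one-manifold with one end

Suppose, for a contradiction, that $\varepsilon(Y_i)>\kappa$ for every $i$. This includes the case $t=0$.

Let $Z=\operatorname{int}W\setminus P$, with cylindrical ends modelled on $Q,Y_1,\dots,Y_t$. Since $W$ is simply connected, $\mu$ normally generates $\pi_1(Z)$. Since $\mu$ has finite order, $b_1(Z)=0$. Since $Z\subset W$, we also have $b^+(Z)=0$. By (G1), the trivial connection $\Theta$ on $Z$ has $H^1=H^2=0$ and index $-3$.

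Let $\mathcal M$ be the moduli space of instantons on $Z$ with energy $\kappa$, limit $\rho$ on $Q$, and limit $\theta$ on each $Y_i$. These are the energy and limits of the broken instanton $(\Theta,B)$. So the index is $-3+1+3=1$.

**Step 1: for a generic metric, $\mathcal M$ is a one-manifold without boundary.**

By (G2), it suffices to show that no $A\in\mathcal M$ has holonomy in $\operatorname{Pin}(2)$. Such an $A$ would define a homomorphism
$$\pi_1(Z)\to\operatorname{Pin}(2)/U(1)=\mathbb Z/2 .$$
Every element of $\operatorname{Pin}(2)\setminus U(1)$ has trace zero. By (1), the holonomy around a meridian far out on the end has nonzero trace. So the homomorphism kills $\mu$, and is therefore trivial. Then $A$ has holonomy in $U(1)$, which contradicts the irreducibility of its limit $\rho$.

**Step 2: no energy escapes along the ends $Y_i$.**

The connection $\theta$ on $Y_i$ is nondegenerate, and hence isolated among flat connections. Choose a closed neighbourhood $\mathcal U$ of its gauge class that contains no other flat class and is small enough for the decay estimate in (G3).

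Given a sequence $A_n\in\mathcal M$, let $s_n\ge0$ be least such that all slices of $A_n$ beyond $s_n$ on this end lie in $\mathcal U$. Suppose that $s_n\to\infty$ along a subsequence. After translation by $s_n$, a further subsequence converges on compact sets to an instanton $A'$ on $\mathbb R\times Y_i$ of energy at most $\kappa$. Its slice at $0$ lies on the frontier of $\mathcal U$, so $A'$ is not flat. All its later slices lie in $\mathcal U$.

As $A'$ has finite energy, its slices converge to flat connections along suitable sequences $s\to\pm\infty$. The limit at $+\infty$ must be $\theta$. So the energy of $A'$ is positive and congruent to $\pm\operatorname{cs}(a)$ for some flat connection $a$. It is therefore at least $\varepsilon(Y_i)>\kappa$, which is a contradiction.

Hence $s_n$ is bounded, and the $A_n$ decay uniformly on this end.

**Step 3: a divergent sequence in $\mathcal M$ subconverges to $(\Theta,B)$.**

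Take a sequence with no convergent subsequence in $\mathcal M$. By Step 2 and (G3), a subsequence converges to an instanton $A_\infty$ on $Z$ together with a nonempty chain of non-flat instantons on $\mathcal C$. The total energy is $\kappa$.

By Lemma 2.1, the chain consists of a single $B\otimes\chi$, and $A_\infty$ is flat with holonomy $\chi$ on $Q$. The prescribed limit gives $\rho\otimes\chi\cong\rho$. By (1), this forces $\chi(\mu)=1$. Since $\mu$ normally generates $\pi_1(Z)$, we get $A_\infty=\Theta$, and hence $\chi=1$.

**Step 4: conclusion.**

We have $\operatorname{Stab}(\Theta)=\operatorname{Stab}(\theta)=SU(2)$, so the space of gluing parameters in (G4) is a point. The instantons near $(\Theta,B)$ therefore form a single ray. By Step 3, the complement of this open ray in $\mathcal M$ is compact.

Thus $\mathcal M$ is a one-manifold without boundary that has exactly one end. No such manifold exists, and Theorem E follows. ∎

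*Remark.* The hypothesis $e\ge3$ is sharp. The sphere $S^4$ contains a projective plane with $e=2$, and blowing up points on it realizes every smaller value.

## 3. Products of tangles

For a tangle $T$, let $\Lambda(T)$ be the closure of $T\sigma^{-w(T)}$. It is a two-component link with linking number zero. Surgery with framing $-1$ on both components gives an integer homology sphere $Y(T)$. Put
$$C(T)=\max\Big\{2,\ \frac1{4\varepsilon(Y(T))}\Big\}.$$

**Proposition 3.1.** *Let $T_1,\dots,T_t$ be tangles such that $N=\sum_i w(T_i)$ is odd, and let $K$ be the closure of $T_1\cdots T_t$. Then*
$$\operatorname{sd}(K)\ \ge\ 2N-2t-\max_iC(T_i).$$

*Proof.* Let $D\subset X=B^4\,\#\,n\overline{\mathbb{CP}}{}^2$ be a disc bounded by $K$, with $[D]^2=-d$.

Choose disjoint balls $B_i\subset S^3$ that meet $K$ in the tangles $T_i$. Replacing each $T_i$ by $\sigma^{w(T_i)}$ gives the torus knot $K'=T(2,N)$. It agrees with $K$ outside the balls.

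Let $V$ be $S^3\times[0,3]$ with the interiors of the four-balls $B_i\times[1,2]$ removed. After rounding corners, $V$ contains the oriented surface
$$F=\big(K\times[0,1]\big)\ \cup\ \Big(\big(K\setminus\textstyle\bigcup_i\operatorname{int}B_i\big)\times[1,2]\Big)\ \cup\ \big(K'\times[2,3]\big).$$
This is an annulus from $K$ to $K'$ with $2t$ discs removed. Its boundary on the $i$-th new three-sphere, oriented as part of $\partial V$, is $\Lambda(T_i)$.

Form a four-manifold $W$ from $V$ by attaching:

- the manifold $X$ along $S^3\times\{0\}$;
- a $(-1)$-framed two-handle along each component of each $\Lambda(T_i)$;
- a four-ball along $S^3\times\{3\}$.

Then $W$ is simply connected and $\partial W=\bigsqcup_iY(T_i)$. Each $\Lambda(T_i)$ has linking number zero, so the intersection form of $W$ is $-I_{n+2t}$.

The knot $K'$ bounds a standard Möbius band in $S^3$. Push its interior into the last four-ball. The union of this band, $F$, $D$ and the $2t$ cores of the handles is an embedded projective plane $P\subset\operatorname{int}W$.

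We compute $e(P)$ by adding relative Euler numbers, using the zero framing on every curve along which the pieces meet.

- The disc $D$ contributes $-d$.
- The surface $F$ contributes $0$. To see this, fill the boundary spheres of $V$ with balls and cap $F$ with pushed-in Seifert surfaces. The result is a closed oriented surface in $S^4$, which has Euler number zero. The Seifert surfaces induce the zero framings, because each $\Lambda(T_i)$ has linking number zero.
- Each core contributes its framing, which is $-1$.
- The Möbius band is attached on the outgoing side, as the cores are. It therefore contributes the framing that it induces on $K'$. This is the torus framing $2N$.

Hence $e(P)=2N-2t-d$. Theorem E gives $e(P)\le\max_iC(T_i)$, as required. ∎

*Proof of Theorem C.* Fix $j\ge1$ and write $M=aj+r$ with $0\le r<j$. Apply Proposition 3.1 to $a$ factors equal to $T^j$ and one factor $T^rR$. For fixed $j$, only finitely many different factors occur as $M$ varies. So there is a constant $C_j$, independent of $M$, with
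$$\operatorname{sd}\big(\widehat{T^MR}\big)\ \ge\ 2w(T)M-\frac{2M}{j}-C_j .$$
Divide by $M$, let $M\to\infty$, and then let $j\to\infty$. ∎

## 4. Twisting bands

The next lemma says that sufficiently twisted bands can be exchanged for any other bands. The total cost in slicing degree is at most one, however many bands there are.

**Lemma 4.1.** *Let $L$ be an oriented link with $s+1$ components. Let $b_1,\dots,b_s$ be disjoint bands, compatible with the orientation, that join it into a knot. For $\mathbf n\in\mathbb Z^s$, let $K(\mathbf n)$ be the knot obtained by adding $n_i$ full twists to $b_i$, with the sign convention of Theorem D.*

*Suppose there is a connected oriented cobordism $S\subset S^3\times[0,1]$ of genus zero from $L$ to a knot $K'$. Then, whenever all the $n_i$ are sufficiently large,*
$$\operatorname{sd}(K')\le\operatorname{sd}(K(\mathbf n))+1 .$$

*Proof.* Blow up one interior point of $S$. Call the new four-manifold $V$, and keep the name $S$ for the proper transform. Then $[S]^2=-1$.

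The exceptional sphere meets $S$ transversely in one point, so a meridian of $S$ is null-homotopic in $V\setminus S$. Since $S$ is connected and $V$ is simply connected, it follows that $V\setminus S$ is simply connected.

Let $c_i\subset S^3\times\{0\}$ be the core arc of $b_i$. The bands join the components of $L$ in the pattern of a tree. We can therefore choose, one after another, disjoint properly embedded arcs $d_i\subset S$ with $\partial d_i=\partial c_i$. At each stage, $d_i$ joins two different boundary circles of the surface cut along the earlier arcs, so the cut surface stays connected. Cutting along all the $d_i$ leaves an annulus.

Push $c_i$ into the interior of $V$, and push $d_i$ off $S$ along a normal field that points along $c_i$ at its ends. This gives a collar for the loop $c_i\cup d_i$ whose inner boundary lies in $V\setminus S$. Since $V\setminus S$ is simply connected, the collar extends to a generically immersed disc $\Delta_i$ with interior in $\operatorname{int}V\setminus S$.

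Blow up all self-intersections and mutual intersections of these discs. These points lie off $S$, so $[S]^2$ is unchanged. We now have disjoint embedded discs $\Delta_i$ in a connected sum $V'$ of $S^3\times[0,1]$ with copies of $\overline{\mathbb{CP}}{}^2$.

The normal direction to $d_i$ in $S$ gives a nowhere zero section of the normal bundle of $\Delta_i$ along $d_i$. It extends over $\Delta_i$, because $\Delta_i$ deformation retracts to $d_i$. Use it to thicken the disc to $\Delta_i\times[-1,1]$, meeting $S$ in $d_i\times[-1,1]$ and meeting $\partial V'$ in $c_i\times[-1,1]$.

Replace each strip $d_i\times[-1,1]$ of $S$ by the two discs $\Delta_i\times\{\pm1\}$. The result is an embedded oriented annulus $S'$. It is homologous to $S$ relative to $\partial V'$, so $[S']^2=-1$.

The outgoing boundary of $S'$ is $K'$. Its incoming boundary is obtained from $L$ by oriented surgery along the bands $c_i\times[-1,1]$. Each of these has the same core as $b_i$, so it differs from $b_i$ by some number $m_i\in\mathbb Z$ of full twists. The incoming boundary is therefore $K(\mathbf m)$.

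Gluing $S'$ to a disc for $K(\mathbf m)$ gives $\operatorname{sd}(K')\le\operatorname{sd}(K(\mathbf m))+1$. If $n_i\ge m_i$ for all $i$, then $K(\mathbf m)$ is obtained from $K(\mathbf n)$ by changing positive crossings to negative ones. Now apply (S3). ∎

*Proof of Theorem D.* Write $L=\widehat T$ for a tangle $T$. Then $w(T)=2\ell$. By Theorem C, we can fix $M$ so large that the knot $K'=\widehat{T^M\sigma}$ satisfies
$$\operatorname{sd}(K')>(4\ell-1)M+1. \tag{2}$$

Let $L_M$ be the split union of $M$ copies of $L$. Two saddle moves turn a split union $\widehat{T^a}\sqcup\widehat T$ into $\widehat{T^{a+1}}$, and one saddle move turns $\widehat{T^M}$ into $K'$. Each of these moves merges two components. Together they give a connected cobordism of genus zero from $L_M$ to $K'$.

Attach a copy of $b$ to each copy of $L$ in $L_M$. Then join consecutive copies by $M-1$ further bands that form the connected sum. Twisting a connected-sum band does not change the knot type. So adding $n$ full twists to all $2M-1$ bands produces $\#^MK_n$.

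For large $n$, Lemma 4.1 and (S2) give
$$\operatorname{sd}(K')\le\operatorname{sd}(\#^MK_n)+1\le M\operatorname{sd}(K_n)+1 .$$
By (2), $\operatorname{sd}(K_n)>4\ell-1$. The slicing degree is an integer, so $\operatorname{sd}(K_n)\ge4\ell$. The remaining inequalities follow from (S1). ∎

*Proof of Theorem A.* The standard diagram of $K$ is positive, and its Seifert surface consists of two discs joined by $2h+1$ twisted bands. Hence $g(K)=g_4(K)=h$ by [Ru2].

Cutting the last band gives the two-component link $P(p_1,\dots,p_{2h})$. Each component uses exactly one strand of each column, and all crossings are positive. So the linking number is $\ell=\frac12\sum_i p_i$. Increasing $r$ by $2$ adds a full twist to the last band. Theorem D therefore gives $c_+(K)\ge\ell$ for large $r$.

For the upper bound, change crossings so that $h$ of the first $2h$ columns become $+1$ and the other $h$ become $-1$. This takes $\sum_i(p_i-1)/2+h=\ell$ changes. These columns then cancel in pairs, and the last column untwists to give the unknot. Thus $\ell\le c_+(K)\le c_4(K)\le u(K)\le\ell$. ∎

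## 5. Fibered positive knots

### 5.1. The tangles

The following construction is modelled on the examples of [KLM]. We specify a positive diagram by its oriented Seifert circles and the positions of the crossings between them. At each crossing, a strand passes from one Seifert circle to the other.

Fix an odd integer $k\ge3$. Take two horizontal lines $U$ (upper) and $U'$ (lower), both oriented from left to right. Mark the points $0,1,\dots,2k+1$ in order on $U$. Define a tangle diagram $T_k$ as follows.

- Join $U$ to $U'$ by crossings at the points $1$ and $3$.
- For $1\le i\le k-1$, add a Seifert circle $O_i$, joined to $U$ by crossings at $2i$ and $2i+3$.
- Add a Seifert circle $O_k$, joined to $U$ by crossings at $0$ and $2k$.

Each $O_i$ is the boundary of a thin arch whose feet are near its two marked points. It lies above $U$ for odd $i$, and between $U$ and $U'$ for even $i$. It is oriented parallel to $U$ at its feet. All crossings are positive.

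The arches can be drawn disjointly. Above $U$, the intervals $[2,5],[6,9],\dots,[2k-4,2k-1]$ are disjoint and lie inside $[0,2k]$. Below $U$, the intervals $[4,7],[8,11],\dots,[2k-2,2k+1]$ are disjoint and lie to the right of $3$.

**Lemma 5.1.** *The diagram $T_k$ is a tangle, and $w(T_k)=2k+1$. One strand has no self-crossings, and the other has exactly one.*

*Proof.* A strand that arrives along $U$ at one foot of $O_i$ passes both crossings of $O_i$, and continues along $U$ from the other foot.

The strand that enters along $U$ reaches $0$ and then runs through the segments
$$[2k,2k+1],\ [2k-2,2k-1],\ \dots,\ [2,3].$$
It crosses to $U'$ at $3$ and exits.

The strand that enters along $U'$ crosses to $U$ at $1$ and runs through
$$[1,2],\ [5,6],\ \dots,\ [2k-1,2k],\ [0,1].$$
It then follows $U'$ from $1$ to $3$, and runs through
$$[3,4],\ [7,8],\ \dots,\ [2k-3,2k-2].$$
It exits along $U$ from $2k+1$.

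These two paths exhaust the diagram. The second strand passes the crossing at $1$ twice. Each of the other $2k+1$ crossings is passed once by each strand. ∎

For odd $M$, let $F_{k,M}$ be the closure of $T_k^M$. It is a positive knot.

### 5.2. Proof of Theorem B, parts 1–3

**Part 1.** The Seifert surface of the diagram of $F_{k,M}$ is a Murasugi sum, along the disc bounded by $U$. The summands are the fiber surface of $T(2,2M)$ and $kM$ positive Hopf bands. By Stallings [Sta], it is a fiber surface. So $F_{k,M}$ is fibered, and
$$2g(F_{k,M})=(2M-1)+kM .$$

Theorem C, Lemma 5.1 and (S1) give
$$u(F_{k,M})\ \ge\ c_4(F_{k,M})\ \ge\ \tfrac12(2k+1)M-o(M).$$

For the upper bound, change crossings in $T_k$ so that one strand lies entirely above the other. Each strand has at most one self-crossing, so the result is $\sigma$ or $\sigma^{-1}$, depending on which strand is on top. Each change lowers $w$ by $2$. Hence reaching $\sigma$ takes $k$ changes, and reaching $\sigma^{-1}$ takes $k+1$.

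Turn $(M+1)/2$ of the factors into $\sigma$ and the others into $\sigma^{-1}$. This gives the unknot, so
$$u(F_{k,M})\le\tfrac12\big((2k+1)M-1\big).$$

**Part 2.** By part 1, the ratio $u/g$ of $F_{k,M}$ tends to $(2k+1)/(k+2)$ as $M\to\infty$, and so does $c_4/g$. This limit tends to $2$ as $k\to\infty$.

Conversely, a fibered positive knot has crossing number at most $4g$ [Cr, Corollary 5.1]. Any diagram can be unknotted by changing at most half of its crossings. So $c_4\le u\le2g$.

**Part 3.** The knot $\mathcal K_n$ is the closure of $T^{2n+1}$ for the positive tangle $T$ of [KLM, §5], which has $w(T)=7$.

This value can be read off from the HOMFLYPT formula in the proof of [KLM, Proposition 5.3]. That formula gives the second Conway coefficient $a_2(\mathcal K_n)=49n^2/2+O(n)$. On the other hand, with $w=w(T)$, the knot $\widehat{T^M}$ differs from $T(2,wM)$ by $O(M)$ delta moves. Each delta move changes $a_2$ by $\pm1$, so $a_2(\widehat{T^M})=w^2M^2/8+O(M)$.

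Theorem C now gives $c_4(\mathcal K_n)\ge7n-o(n)$. The upper bound $u(\mathcal K_n)\le7n+2$ and the equality $g(\mathcal K_n)=5n+2$ are in [KLM, Proposition 5.3]. ∎

## 6. An explicit threshold

To prove part 4 of Theorem B, we replace $Y(T_3)$ by a Brieskorn sphere, whose Chern–Simons invariants are known. The first lemma is a quantitative form of the familiar fact that every knot can be obtained from a torus knot by crossing changes of one sign.

**Lemma 6.1.** *Let $J$ be a knot that has a diagram with at most $c$ crossings, where $c\ge2$. Then a sequence of positive-to-negative crossing changes turns $J$ into a torus knot $T(p,-q)$ with $p\ge2$, $q\ge1$ and $pq\le2(c+1)^4$.*

*Proof.* We may assume that the diagram has at least one crossing. It then has $p$ Seifert circles, with $2\le p\le c+1$. By Vogel [V], $J$ is the closure of a braid $\beta$ on $p$ strands of length at most $c+(p-1)(p-2)\le c^2$.

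Put $\delta=\sigma_1\cdots\sigma_{p-1}$. After conjugating $\beta$ by a word of length at most $p(p-1)/2$, we may assume that $\beta\delta$ is a pure braid. Its length is less than $2(c+1)^2$. A pure braid can be made trivial by changing crossings in any of its diagrams. So $\beta\delta$ is a product of $m<2(c+1)^2$ conjugates of $\sigma_1^{\pm2}$.

Inserting a conjugate of $\sigma_1^{-2}$ into a braid is a positive-to-negative crossing change. The central element $\delta^{-p}$ is a product of conjugates of $\sigma_1^{-2}$, one of which is $\sigma_1^{-2}$ itself. Such insertions can therefore turn each of the $m$ factors into $\delta^{-p}$. This turns $\beta$ into $\delta^{-q}$, where $q=pm+1\le2(c+1)^3$. ∎

*Proof of Theorem B, part 4.* Write $\Lambda(T_3)=L_1\cup L_2$. By Lemma 5.1, this link has a diagram in which $L_1$ has no self-crossings, $L_2$ has one, and the two components cross $14$ times. So $(-1)$-surgery on $L_1$ gives $S^3$ and turns $L_2$ into a knot $J$.

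We first bound the crossing number of $J$. Two consecutive crossings along $L_1$, one over and one under, can be interchanged by sliding one strand of $L_2$ past the other. This adds two self-crossings of $L_2$. After at most $49$ interchanges, $L_1$ consists of one overpass and one underpass.

One of these two arcs has at most $7$ crossings. Reroute the other arc alongside it, so that $L_1$ becomes a small loop around at most $7$ strands. The surgery puts a full twist into these strands, which adds at most $42$ crossings. So $J$ has a diagram with at most $1+98+42=141$ crossings.

By Lemma 6.1, positive-to-negative crossing changes turn $J$ into $T(p,-q)$ with
$$pq\le2\cdot142^4<10^9 .$$

Now repeat the proof of Proposition 3.1 for $M$ factors equal to $T_3$, with the following change at each copy of $\Lambda(T_3)$.

1. Attach the $(-1)$-framed handle along $L_1$. The zero framing of $L_2$ becomes the zero framing of $J$, because the linking number is zero.
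2. Attach the cobordisms and null-homologous annuli given by (S3), leading from $J$ to $T(p,-q)$.
3. Attach a $(-1)$-framed handle along $T(p,-q)$.

The manifold $W$ is still simply connected and negative definite, and $e(P)$ is unchanged. Each boundary component is now the Brieskorn sphere $\Sigma(p,q,pq-1)$, which is $S^3$ if $q=1$.

The Chern–Simons invariants of $\Sigma(a_1,a_2,a_3)$ are multiples of $1/(4a_1a_2a_3)$ [FS]. Theorem E therefore gives $e(P)\le pq(pq-1)<10^{18}$. Here $N=7M$ and $t=M$, so
$$4c_4(F_{3,M})\ \ge\ \operatorname{sd}(F_{3,M})\ >\ 12M-10^{18}.$$
For $M>10^{18}$, the right side exceeds $10M-2=4g(F_{3,M})$. ∎
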